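\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Unpaired ends in the planar Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu and Wei proved that the ends of a finite Morse index solution of the elliptic sine-Gordon equation in the plane come in opposite pairs. This fact underlies the theorem of Chodosh and Mantoulidis that sine-Gordon phase transitions on surfaces converge to immersed geodesics. We show that the pairing fails for the standard quartic potential: for every $k\ge3$ there is a solution with $2k$ ends, no two of which are opposite. Moreover, the directions of the ends satisfy no analytic relation other than the balance of forces. The solutions are glued from four-ended solutions without threshold resonances. The pairing is broken by an exponentially small force, carried by the internal mode of the one-dimensional profile, which we compute to leading order.
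\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The singularities of phase transitions on surfaces are modelled by entire solutions of the Allen--Cahn equation
\begin{equation}\label{AC}
\Delta u=W'(u)\ \text{ in }\RR^2,\qquad W(u)=\tfrac12(1-u^2)^2 ,
\end{equation}
which becomes $\Delta u=u^3-u$ after a rescaling. The basic solution is the profile $H(t)=\tanh t$, whose tension is $\sigma:=\int_\RR H'^2\,\dd t=\frac43$. A solution $u$ is called \emph{$2k$-ended} if there are $2k$ half-lines with distinct directions, and sectors around them covering the plane, such that in each sector
\[
u(X)=\pm H(t)+O(e^{-c|X|}),\qquad c>0,
\]
where $t$ is the signed distance to the line containing the half-line \cite{dkp}. Such solutions have finite Morse index \cite{klp1}. Conversely, Wang and Wei \cite{ww} showed that finite Morse index implies finitely many ends.

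The unit direction vectors of the ends are always \emph{balanced}, i.e.\ their sum is zero \cite{gui,dkp}. For $k=2$ this forces them to form two opposite pairs. For $k\ge3$ the balanced configurations depend on $2k-2$ parameters, and those made of opposite pairs on only $k$. For one potential it is known that only the latter occur.

\begin{theorem}[Liu and Wei \cite{lw}]\label{thm-lw}
If $W$ is replaced by the sine-Gordon potential $1+\cos(\pi u)$, then the ends of every solution with values in $(-1,1)$ and finite Morse index come in opposite pairs.
\end{theorem}

Chodosh and Mantoulidis \cite{cm} used this theorem to show that, on a closed surface, sine-Gordon solutions of bounded energy and index converge to unions of closed immersed geodesics rather than to general geodesic nets. They deduced that the $p$-widths are attained by such unions. For general potentials a conclusion of this kind is known when the index is at most one \cite{man}.

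The proof of Theorem~\ref{thm-lw} uses integrability, and one has to ask whether the pairing of ends persists for the standard equation \eqref{AC}. To our knowledge this has remained open. The four-ended solutions \cite{klp1,klp2} and the dihedral saddle solutions \cite{acm} are paired by symmetry. The solutions with almost parallel ends of del Pino, Kowalczyk, Pacard and Wei \cite{dkpw} are paired to leading order, because the Toda system is integrable. The solutions of Kowalczyk, Liu, Pacard and Wei \cite{klpw} follow $k$ straight lines and are paired in the limit where the crossings move apart. In the last two constructions it was not decided whether the pairing is exact.

We show that it fails in general. Let $k\ge3$, and let $\mathcal B$ be the open set of all $\beta=(\beta_1,\dots,\beta_{k-1})$ with
\begin{equation}\label{beta}
0<100k\,\beta_l<\beta_{l+1}\quad(1\le l\le k-2),\qquad \beta_{k-1}<\tfrac1{100}.
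\end{equation}
Put $e_0:=(1,0)$ and $e_l:=(\sin\beta_l,\cos\beta_l)$, and denote by $R_\vartheta$ the rotation by the angle $\vartheta$. For a small vector $a=(a_0,\dots,a_{k-1})$ consider the $2k$ directions
\begin{equation}\label{dirs}
-e_i,\quad R_{a_i}e_i,\qquad i=0,\dots,k-1 .
\end{equation}
Thus $a_i$ is the angle by which the $i$-th line is broken. If the directions are balanced, then $a_1,\dots,a_{k-2}$ determine $a_0$ and $a_{k-1}$, by the inverse function theorem. As coordinates we use
\[
S_l(a):=\sum_{j=1}^l a_j\cos\beta_j,\qquad l=1,\dots,k-2 .
\]

\begin{theorem}\label{thm-main}
Let $k\ge3$. For almost every $\beta\in\mathcal B$ and every $\Lambda\ge1$ there is $a_*>0$ with the following property. If $|a|<a_*$, the directions \eqref{dirs} are balanced, and
\[
S_1(a)\ne0,\qquad \Lambda^{-1}\le S_l(a)/S_1(a)\le\Lambda\quad(1\le l\le k-2),
\]
then \eqref{AC} has a $2k$-ended solution whose ends have the directions \eqref{dirs}.
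\end{theorem}

For $k=3$ the last assumption reduces to $a_1\neq0$. The following consequence answers the above question.

\begin{corollary}\label{cor-main}
Let $k\ge3$.
\begin{itemize}
\item[(i)] Equation \eqref{AC} has a $2k$-ended solution $u$ no two ends of which are opposite.
\item[(ii)] The configurations of directions of $2k$-ended solutions do not form a null set among the balanced configurations. In particular, they lie in no analytic hypersurface.
\item[(iii)] The functions $u(\cdot/\varepsilon)$ solve $\varepsilon^2\Delta u=W'(u)$ in the unit disk with bounded energy and Morse index, and their limit interface consists of $2k$ radii and contains no diameter.
\end{itemize}
\end{corollary}

So the local regularity statement behind \cite{cm} is false for the standard potential. We do not determine all attainable configurations, and we do not construct examples on a closed surface.

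Our starting point is the recent work of Pankrashkin \cite{pank} on Robin Laplacians in sectors. He shows that bounded solutions at the edge of the essential spectrum exist only for exceptional opening angles. For the other angles he obtains estimates on large truncated sectors by normalizing a counterexample in $L^\infty$ and proving that its limit would be such a solution. We carry this idea over to the operators $\cL_u:=-\Delta+W''(u)$, whose essential spectrum starts at $0$. Solutions of $\cL_uF=0$ are called Jacobi fields, and the translations $T\cdot\nabla u$ with $T\in\RR^2$ are always bounded ones.

\begin{definition}\label{def-res}
A four-ended solution has a \emph{threshold resonance} if it has a bounded Jacobi field that is not a translation. An angle $\alpha\in(0,\frac\pi2]$ is \emph{non-resonant} if some four-ended solution without threshold resonance has its ends parallel to two lines meeting at the angle $\alpha$.
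\end{definition}

The text is organized as follows. Section~\ref{sec2} collects linear estimates and the properties of the stress tensor. In Section~\ref{sec3} we show that almost every angle is non-resonant; Sard's theorem replaces the dilation argument of \cite{pank} here. We also find the tails of four-ended solutions. For an almost right angle the tail is a multiple of the internal mode of $H$, and Modica's inequality shows that its coefficient is not zero. In Section~\ref{sec4} we glue four-ended solutions along a comb of lines with spacing $L$. The end-to-end scheme is that of \cite{klpw}. We give a separate proof, based on the $L^\infty$ argument of \cite{pank}, because we need an error smaller than $e^{-\sqrt3L/2}$. In Section~\ref{sec5} we show that two neighboring crossings raise the tension of the edge between them by a positive multiple of $e^{-\sqrt3L}$, and that this breaks the lines. The sine-Gordon profile has no internal mode, so this force is absent in Theorem~\ref{thm-lw}. The role of the internal mode is familiar from kink collisions \cite{csw}, and the result may be compared with the inelasticity of soliton collisions \cite{mm}.

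\section{Preparations}\label{sec2}

The letter $c$ denotes positive constants that may change from line to line. Pointwise estimates for solutions of \eqref{AC}, and for smooth functions built from them, include derivatives of any fixed order; these follow from interior elliptic estimates. We write $J:=R_{\pi/2}$.

\subsection{Model operators}

We have $W''(\pm1)=4$. The operator $A:=-\partial_t^2+W''(H)=-\partial_t^2+4-6\sech^2t$ in $L^2(\RR)$ has spectrum $\{0,3\}\cup[4,\infty)$. Its eigenfunctions are $H'=\sech^2t$ and the \emph{internal mode} $\psi:=\sech t\tanh t$, and
\begin{equation}\label{psi}
\psi'+2H\psi=\sech t,\qquad \int_\RR\sech^2t\,\dd t=3\int_\RR\psi^2\,\dd t=2 .
\end{equation}

\begin{lemma}\label{lem-bulk}
Let $\phi$ be a function on $\RR^2$ with Lipschitz constant less than $2$. If $z=O(e^{|X|})$ and $(-\Delta+4)z=O(e^{-\phi})$, then $z=O(e^{-\phi})$.
\end{lemma}

\begin{proof}
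The function $z$ is the convolution of $(-\Delta+4)z$ with $\frac1{2\pi}K_0(2|X|)$, and this kernel is integrable against $e^{\lambda|X|}$ for $\lambda<2$.
\end{proof}

\begin{lemma}\label{lem-ode}
Let $\lambda\in(0,2)\setminus\{\sqrt3\}$. Suppose that $z=O(e^{|s|})$ and $(-\partial_s^2+A)z=O(e^{-\lambda|s|})$, both in the norm of $L^2(\RR,\dd t)$. Then in the same norm
\[
z=(a+bs)H'+\kappa\,e^{-\sqrt3s}\psi+O(e^{-\lambda s}),\qquad s\to+\infty,
\]
with some $a,b,\kappa\in\RR$, and similarly for $s\to-\infty$.
\end{lemma}

\begin{proof}
Decompose $z$ according to the spectrum of $A$. The $H'$-component is integrated twice. The $\psi$-component is the convolution of its source with $e^{-\sqrt3|s|}/(2\sqrt3)$. The rest is the convolution with $e^{-\sqrt A|s|}/(2\sqrt A)$, whose norm on that subspace is at most $e^{-2|s|}$.
\end{proof}

The same decomposition shows that a bounded solution of $(-\partial_s^2+A)F=0$ is a multiple of $H'$; note that $F=O(e^{-|t|})$ by Lemma~\ref{lem-bulk}.

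\begin{lemma}\label{lem-asym}
Let $V=W''(H(t))+O(e^{-c|X|})$ in sectors around finitely many half-lines with distinct directions, the sectors covering the plane. Let $s$ be the outward coordinate along each half-line. There is $\delta_0>0$, depending only on $c$ and the directions, such that each solution $F=O(e^{\delta_0|X|})$ of $-\Delta F+VF=0$ satisfies
\[
F=(a_j+b_js)H'(t)+O(e^{-\delta_0|X|})
\]
in the $j$-th sector. For two such solutions one has
\begin{equation}\label{green}
\sum_j(a_j\tilde b_j-\tilde a_jb_j)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $d$ be the distance to the half-lines, and assume $c\le1$. Lemma~\ref{lem-bulk} gives $F=O\big(e^{\delta_0|X|}(e^{-d}+e^{-c|X|})\big)$. For small $\delta_0$, therefore, $F$ decays exponentially outside narrow cones around the half-lines. Multiply $F$ by a cutoff adapted to one such cone and apply Lemma~\ref{lem-ode}. The identity \eqref{green} is Green's formula on large disks.
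\end{proof}

\subsection{The stress tensor}

Let $u$ solve \eqref{AC} and put $D:=W(u)-\frac12|\nabla u|^2$. The conservation of the stress tensor means that there is a function $U$ with
\[
\nabla^2U=D\,I+\nabla u\otimes\nabla u ,
\]
see e.g.\ \cite{gui,smy}. This matrix is unchanged when $u$ is replaced by $-u$, and it is $O\big((1-u^2)^2+|\nabla u|^2\big)$. In orthonormal coordinates $(s,t)$, with $g:=1-u^2$, we have
\begin{align}
\dd U_t&=\dd\big(u-\tfrac13u^3\big)+\tfrac12\big((u_t-g)^2-u_s^2\big)\dd t+u_s(u_t-g)\,\dd s,\label{Ut}\\
\dd U_s&=u_su_t\,\dd t+\tfrac12\big(g^2-u_t^2+u_s^2\big)\dd s.\label{Us}
\end{align}
If $u$ is $2k$-ended, then $\nabla U$ has a limit at infinity between any two consecutive ends. By \eqref{Ut}--\eqref{Us}, when an end is crossed in the direction of its unit normal $n$, this limit increases by $\sigma n$. In particular the ends are balanced.

Modica's inequality states that $D\ge0$ for bounded solutions \cite{mod}, and $D>0$ everywhere unless $u$ is one-dimensional \cite{cgs}. Furthermore, $\nabla D=(u_xu_{yy}-u_yu_{xy},\,u_yu_{xx}-u_xu_{xy})$ is $|\nabla u|^2$ times the rotated gradient of the argument of $\nabla u$. Hence
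\begin{equation}\label{Deq}
\dive\big(|\nabla u|^{-2}\nabla D\big)=0\quad\text{where }\nabla u\neq0 .
\end{equation}

\section{Threshold resonances and tails of four-ended solutions}\label{sec3}

\subsection{Non-resonant angles}

We use the following results of Kowalczyk, Liu and Pacard \cite{klp1}, which build on the moduli space theory of \cite{dkp}.

\begin{proposition}\label{prop-klp}
A four-ended solution has no non-trivial exponentially decaying Jacobi field. The four-ended solutions that are even in both variables form a smooth one-dimensional manifold. Their ends have polar angles $\theta,\ \pi-\theta,\ \pi+\theta,\ -\theta$, and the smooth function $\theta$ takes every value in $(0,\frac\pi2)$.
\end{proposition}

Smoothness means here that the asymptotic half-lines and the exponentially decaying remainder depend smoothly on a parameter.

\begin{lemma}\label{lem-nonres}
Almost every angle is non-resonant.
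\end{lemma}

\begin{proof}
By Sard's theorem it suffices to show that a solution $u$ at which $\theta'\ne0$ has no threshold resonance. Number the ends cyclically, and let $n_j$ be the direction of the $j$-th end rotated by $J$. In Lemma~\ref{lem-asym} choose the sign of $H'$ on that end so that it is asymptotic to $n_j\cdot\nabla u$.

The rotation field $JX\cdot\nabla u$ has slopes $(b_j)=(1,1,1,1)$. The derivative of $u$ along the manifold is a Jacobi field with slopes $-\theta'\cdot(1,-1,1,-1)$. A bounded Jacobi field $F$ has zero slopes, so \eqref{green} gives $a_1+a_3=a_2+a_4=0$. Therefore $a_j=T\cdot n_j$ for some $T\in\RR^2$. Then $F-T\cdot\nabla u$ decays exponentially, and it vanishes by Proposition~\ref{prop-klp}.
\end{proof}

\subsection{Decay along the ends}

Fix a smooth odd function $\zeta$ equal to $\sgn$ outside $[-1,1]$. Let $\bar t_i=n_i\cdot X$, $i=1,2$, be the signed distances to two lines meeting at a non-resonant angle $\alpha$. The solution found in Lemma~\ref{lem-nonres} is centrally symmetric. After a rotation, and a change of sign if needed, it thus provides numbers $\varrho_1,\varrho_2$ with the following property. For any constants $c_1,c_2$, a translate $u$ of it satisfies
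\begin{equation}\label{wdef}
w:=u-H(t_1)H(t_2)=O(e^{-c|X|}),
\end{equation}
where
\[
t_1:=\bar t_1-c_1-\varrho_1\zeta(\bar t_2),\qquad t_2:=\bar t_2-c_2-\varrho_2\zeta(\bar t_1).
\]
Put $m:=\min\{|\bar t_1|,|\bar t_2|\}$, $M:=\max\{|\bar t_1|,|\bar t_2|\}$ and $\mu:=1.98$.

\begin{lemma}\label{lem-tail}
The following estimates hold.
\begin{itemize}
\item[(a)] $w=O(e^{-\mu m})$.
\item[(b)] If $\alpha<\frac1{100}$, then $w=O(e^{-\mu M})$.
\item[(c)] If $\alpha>\frac\pi2-\frac1{100}$, then $w=O(e^{-\sqrt3M})$. Moreover, consider the end parallel to the first line on which $\pm\bar t_2>0$. With $t=t_1$ and with $s$ the outward coordinate along it,
\begin{equation}\label{tail}
\pm u=H(t)+\kappa_\pm e^{-\sqrt3s}\psi(t)+O(e^{-1.9s})\quad\text{for }|t|\le3s,
\end{equation}
and $\kappa_\pm<0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $P:=H(t_1)H(t_2)$. Where $t_1$ and $t_2$ are affine,
\[
\Delta P-W'(P)=2H'(t_1)H'(t_2)(n_1\cdot n_2-P).
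\]
Where $t_1$ is not affine, $t_2$ is bounded and the additional terms are $O(H'(t_1))$, and vice versa. Hence
\begin{equation}\label{weq}
-\Delta w+W''(P)w=O\big(e^{-2|t_1|-2|t_2|}\big)+O(w^2).
\end{equation}

\emph{Step 1: proof of} (a). We have $W''(P)=4+O(e^{-2m})$. If $w=O(e^{-\lambda m})$, then \eqref{weq} and Lemma~\ref{lem-bulk} improve $\lambda$ to $\min\{2\lambda,\mu\}$. We start from \eqref{wdef} and iterate.

\emph{Step 2: decay in $M$.} Assume $w=O(e^{-\lambda M})$ and let $0<\nu\le\min\{2\lambda,\mu\}$. Put $z:=\eta(\bar t_2)w$, where $\eta$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. On the support of $z$ the function $t=t_1$ is affine. We extend it affinely and complete it to orthonormal coordinates $(s,t)$, so that
\[
\bar t_2=s\sin\alpha\pm t\cos\alpha+O(1).
\]
By \eqref{weq}, the function $f:=(-\partial_s^2+A)z$ is $O(e^{-\nu|\bar t_2|})$, and it is also $O(e^{-c|X|})$. By Lemma~\ref{lem-bulk} both bounds hold for $z_0:=(-\Delta+4)^{-1}f$. The difference $z_1:=z-z_0$ decays exponentially and solves
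\[
(-\partial_s^2+A)z_1=6\sech^2t\;z_0=O\big(e^{-\nu|s|\sin\alpha}\,e^{-(2-\nu)|t|}\big).
\]
If $\nu\sin\alpha<\sqrt3$, then Lemma~\ref{lem-ode} and elliptic estimates give $z_1=O(e^{-\nu|s|\sin\alpha})$ uniformly in $t$. It follows that
\[
(-\Delta+4)z_1=6\sech^2t\,(z_0+z_1)=O(e^{-\nu|\bar t_2|}),
\]
and so $z=O(e^{-\nu|\bar t_2|})$. Repeating this for the other half-plane and for the other line, we obtain $w=O(e^{-\nu M})$. Iteration proves (b).

In case (c) we iterate until $2\lambda\ge\mu$ and then take $\nu=\mu$. Now Lemma~\ref{lem-ode} gives $z_1=O(e^{-\sqrt3|s|})$, which yields $w=O(e^{-\sqrt3M})$ as before. It also gives
\[
z_1=\kappa_+e^{-\sqrt3s}\psi+O(e^{-\mu s\sin\alpha}),\qquad s\to+\infty .
\]
For $|t|\le3s$ we have $\bar t_2\ge0.969\,s-O(1)$, so $z_0$ and $P-H(t)$ are $O(e^{-1.9s})$. This proves \eqref{tail}.

\emph{Step 3: the sign of $\kappa_\pm$.} By \eqref{tail} and \eqref{psi},
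\begin{equation}\label{Dtail}
D(s,0)=-\kappa_\pm e^{-\sqrt3s}+O(e^{-1.9s}).
\end{equation}
By \eqref{Deq}, the positive function $Q:=D/|\nabla u|$ solves $-\Delta Q+qQ=0$ with $q:=|\nabla u|\,\Delta(|\nabla u|^{-1})$. On every strip $|t|\le r$, the potential $q$ converges uniformly to $4-2\sech^2t$ as $s\to\infty$.

The spectrum of $-\partial_t^2+4-2\sech^2t$ starts at $3$. Choose $r$ so that its lowest Dirichlet eigenvalue on $(-r,r)$ is less than $3.1$, and let $Q_r>0$ be the eigenfunction. For large $s$ we have $q\ge1$, and $e^{-1.8s}Q_r(t)$ is a subsolution because $1.8^2>3.1$. The maximum principle in a half-strip gives $D(s,0)\ge c\,e^{-1.8s}$. Comparing with \eqref{Dtail} we find $\kappa_\pm<0$.
\end{proof}

\section{Solutions near a comb of lines}\label{sec4}

\subsection{The arrangement}

From now on $\beta\in\mathcal B$ is fixed so that the angle between any two of the directions $e_i$ is non-resonant. By Lemma~\ref{lem-nonres} this holds for almost every $\beta$. We also fix a sign $\epsilon=\pm1$ and a number $h_*\ge1$. For large $L$ and $h\in[-h_*,h_*]^{k-2}$ put
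\[
x_1:=L,\qquad x_{l+1}:=x_l+L+h_l .
\]
All estimates below are uniform in $L$ and $h$.

Let $\ell_0$ be the $x$-axis, and let $\ell_l$ be the line through $(\epsilon x_l,0)$ with direction $e_l$. We orient $\ell_i$ by $e_i$ and denote by $\bar t_i$ the signed distance to $\ell_i$ in the direction $n_i:=Je_i$. The lines divide the plane into \emph{cells}, \emph{edges} and \emph{vertices}. A vertex is identified with a pair $v=\{i,j\}$. The vertices and the bounded edges on $\ell_0$ are called \emph{principal}. An unbounded edge is \emph{incoming} if it has direction $-e_i$, and \emph{outgoing} if it has direction $e_i$.

\begin{lemma}\label{lem-geo}
For large $L$ the following holds.
\begin{itemize}
\item[(i)] No closed disk of radius $0.47L$ meets three of the lines.
\item[(ii)] If $|\bar t_0|,|\bar t_l|\le0.53L$ at some point, then all other lines are at a distance greater than $0.46L$ from it.
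\end{itemize}
\end{lemma}

\begin{proof}
We may take $\epsilon=1$. Rescale by $L$ and neglect $h/L$, which the margins below allow. Then $\ell_l$ is the graph $x=f_l(y):=l+y\tan\beta_l$. For $|y|\le0.53$ the numbers $f_l(y)$ differ by more than $0.994$. This gives (ii), and also (i) for triples containing $\ell_0$.

Let $1\le i<j<l$. If a disk of radius $0.48$ centered at height $y$ meets $\ell_i,\ell_j,\ell_l$, then $f_i(y),f_j(y),f_l(y)$ differ by at most $0.97$. So $|y|(\tan\beta_l-\tan\beta_i)\le k$, and \eqref{beta} gives $|y|(\tan\beta_j-\tan\beta_i)\le0.01$. But then $f_j(y)-f_i(y)\ge0.99$, a contradiction.
\end{proof}

\subsection{The approximate solution}

For each pair of lines let $\varrho_{ij}$ and $\varrho_{ji}$ be the numbers denoted by $\varrho_1$ and $\varrho_2$ in Section~\ref{sec3}. For $v=\{i,j\}$ put
\[
t_i:=\bar t_i-\sum_{l\ne i}\varrho_{il}\,\zeta(\bar t_l),\qquad
t_{v,i}:=\bar t_i-\varrho_{ij}\,\zeta(\bar t_j)-\sum_{l\notin v}\varrho_{il}\sgn\bar t_l(v).
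\]
Let $u_v=H(t_{v,i})H(t_{v,j})+w_v$ be the corresponding four-ended solution \eqref{wdef}. For large $L$ the last sum is a fixed number, so $u_v$ and $w_v$ are fixed functions translated to the position of $v$. Lemma~\ref{lem-tail}(c) applies to the principal vertices and Lemma~\ref{lem-tail}(b) to all others. We define
\begin{equation}\label{u0}
u_0:=\prod_iH(t_i)+\sum_vw_v\prod_{l\notin v}H(t_l),\qquad E:=\Delta u_0-W'(u_0).
\end{equation}

Let $d_i$ be the distance to the union of the lines other than $\ell_i$. Where $d_i>1$, the function $t_i$ is locally affine. Every vertex involves a line other than $\ell_i$, so Lemma~\ref{lem-tail} gives
\begin{equation}\label{near1}
u_0=\pm H(t_i)+O(e^{-d_i}).
\end{equation}
Choose $R$ so large that for $|X|\ge RL$ all lines but one are at a distance at least $c|X|$. There \eqref{near1} gives $E=O(e^{-c|X|})$.

We say that a line is \emph{near} a point if their distance is at most $0.46L$. A term is \emph{negligible} if it is $O(e^{-0.9L})$.

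\begin{lemma}\label{lem-err}
The error $E$ is negligible. More precisely, up to negligible terms,
\begin{itemize}
\item[(0)] $u_0=\pm1$ where no line is near;
\item[(1)] $u_0=\tilde H+\sum_v(\pm u_v-\tilde H)$ where only $\ell_i$ is near; here $\tilde H=\pm H(t_i)$, and the sum runs over the principal vertices $v\ni i$ whose two lines are both within $0.53L$;
\item[(2)] $u_0=\pm u_v$ where both lines of $v$ are near.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-geo}(i) at most two lines are near. If $\ell_l$ is not near, then $H(t_l)=\pm1+O(e^{-0.92L})$. Note that $0.46\mu>0.9$ and $0.53\sqrt3>0.9$. By Lemma~\ref{lem-tail}, therefore, $w_v$ is negligible except in two cases. Either both lines of $v$ are near, or $v$ is principal, one of its lines is near and the other is within $0.53L$.

In both cases the point lies in a parallelogram centered at $v$ to which no third line is near, by Lemma~\ref{lem-geo}. On this parallelogram $t_i=t_{v,i}$ for $i\in v$, and the other factors in \eqref{u0} are constant signs up to negligible terms. This proves (0), (1) and (2).

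In (0) and (2) the main term is an exact solution. In (1), both $\tilde H$ and $\pm u_v$ are exact solutions, and their differences are $O(e^{-0.79L})$. The error of the superposition is quadratic in these differences, hence negligible.
\end{proof}

\subsection{Weighted spaces}

Choose $\vartheta>0$ so that the closed cones $\Gamma_e(4\vartheta)$ of half-angle $4\vartheta$ around the $2k$ directions $e=\pm e_i$ meet only at the origin. Increase $R$ so that all vertices lie in $B_{RL/2}$ and, outside $B_{RL}$, each unbounded edge lies in its cone $\Gamma_e(\vartheta)$.

We use smooth cutoffs $\chi_e$ and a smooth weight $\varpi$ such that $\chi_e$ and $\varpi/L$ are fixed functions of $X/L$. The cutoff $\chi_e$ is supported in $\Gamma_e(3\vartheta)\setminus B_{RL}$ and equals $1$ on $\Gamma_e(2\vartheta)\setminus B_{2RL}$. The weight satisfies $\varpi\ge|X|/2$, and $\varpi=X\cdot e$ on the support of $\chi_e$. Outside $B_{2RL}$ they are homogeneous of degree $0$ and $1$ respectively. For small $\delta>0$ let $\cH^0$ and $\cH^2$ be the spaces with norms
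\[
\|f\|_0:=\|e^{\delta\varpi}f\|_{L^2},\qquad \|\varphi\|_2:=\|e^{\delta\varpi}\varphi\|_{H^2}.
\]
The letter $C_0$ denotes constants independent of $\delta$. All other constants may depend on $\delta$. Put $\cL_0:=-\Delta+W''(u_0)$.

\begin{lemma}\label{lem-ext}
For large $L$ and all $\varphi\in\cH^2$,
\[
\|\varphi\|_2\le C\big(\|\cL_0\varphi\|_0+\|e^{\delta\varpi}\varphi\|_{L^2(B_{3RL})}\big).
\]
\end{lemma}

\begin{proof}
The operator $-(\partial_s-\delta)^2+A$ is an isomorphism from $H^2(\RR^2)$ to $L^2(\RR^2)$, because its symbol $(\tau+\mathrm i\delta)^2+A$ is uniformly invertible for $\tau\in\RR$. By \eqref{near1}, $\cL_0$ differs from $-\partial_s^2+A$ by $O(e^{-cL})$ on the support of $\chi_e$. This gives an estimate for $\chi_e\varphi$.

Outside $B_{2RL}$, on the support of $1-\sum_e\chi_e$, the operator $\cL_0$ differs from $-\Delta+4$ by $O(e^{-cL})$. The latter operator is invertible in the weighted spaces for small $\delta$. In $B_{2RL}$ we use interior elliptic estimates. All commutators with the cutoffs are $O(L^{-1})\|\varphi\|_2$ and can be absorbed.
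\end{proof}

\subsection{An estimate from non-resonance}

The next lemma is the only place where non-resonance is used.

\begin{lemma}\label{lem-int}
Let $L$ be large and let $F\in H^2_{\mathrm{loc}}$ grow at most linearly. Assume that $f:=\cL_0F\in\cH^0$ and that $\chi_{-e_i}F\in\cH^2$ for all $i$. Then
\[
N:=\sup_X\frac{|F(X)|}{1+|X|/L}\le CL\,\|f\|_0 .
\]
The same holds if all $-e_i$ are replaced by $e_i$.
\end{lemma}

\begin{proof}
If not, there is a sequence with $L\to\infty$, $N=1$ and $L\|f\|_0\to0$. We pass to subsequences freely.

For an edge $\gamma\subset\ell_i$ let $t$ be the affine function that agrees with $t_i$ along $\gamma$, and let $s:=X\cdot e_i$. For $s$ in the range of $\gamma$, let $d(s)$ be the distance to the endpoints of $\gamma$, and put
\[
\phi_\gamma(s):=\int_\RR F(s,t)H'(t)\,\dd t,\qquad f_\gamma(s):=\int_\RR f(s,t)H'(t)\,\dd t .
\]
From $AH'=0$, \eqref{near1} and the Cauchy--Schwarz inequality we obtain
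\begin{equation}\label{phi2}
\phi_\gamma''=-f_\gamma+O(e^{-cd(s)}),\qquad \int(L+|s|)\,|f_\gamma|\,\dd s\le CL\|f\|_0=o(1).
\end{equation}
We claim that on every edge
\begin{align}
\phi_\gamma'(s)&=o(L^{-1})+O(e^{-cd(s)}),\label{slope}\\
\phi_\gamma(s)&=o(1)\,(1+|s|/L)+O(e^{-cd(s)}).\label{value}
\end{align}
On the incoming edge of $\ell_i$ this follows by integrating \eqref{phi2} from infinity. We proceed along $\ell_i$. Assume the claim for an edge $\gamma$ that ends at the vertex $v=\{i,j\}$, where $s=s_v$, and let $\gamma^+$ be the next edge.

\emph{Slopes.} The function $Z:=e_j\cdot\nabla u_v$ is a Jacobi field of $u_v$. On each side of $v$ it has the form
\[
Z=\pm(e_j\cdot n_i)H'(t)+O(e^{-c|X-v|}),
\]
and $e_j\cdot n_i\neq0$. Apply Green's formula to $F$ and $Z$ in the strip $|s-s_v|\le L/4$. In this strip $\cL_0Z=O(e^{-cL-c|t|})$, by Lemma~\ref{lem-err}(2) and the decay of $Z$ in $t$. We obtain
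\[
|\phi_{\gamma^+}'(s_v+L/4)|\le|\phi_\gamma'(s_v-L/4)|+C\|f\|_0+O(e^{-cL})=o(L^{-1}).
\]
Together with \eqref{phi2} this proves \eqref{slope} for $\gamma^+$.

\emph{Values.} The translates of $F$ centered at $v$ converge locally uniformly to a bounded Jacobi field of $u_v$. As there is no threshold resonance, the limit is $T_v\cdot\nabla u_v$ for some $T_v\in\RR^2$. Along both ends parallel to $\ell_i$, its projections onto $H'$ converge exponentially to $\pm\sigma\,T_v\cdot n_i$. Hence \eqref{value} for $\gamma$ gives $T_v\cdot n_i=0$. For each fixed $r$ we then have $\phi_{\gamma^+}(s_v+r)=O(e^{-cr})+o(1)$. Integrating \eqref{slope} from $s_v+r$ and letting $r\to\infty$ slowly, we obtain \eqref{value} for $\gamma^+$.

The claim is proved. Applying it to both lines through $v$, we also see that $T_v=0$ for every vertex.

Now choose points $X_L$ with $|F(X_L)|\ge\frac12(1+|X_L|/L)$. The functions $F(X_L+\cdot)/(1+|X_L|/L)$ converge to a bounded function $F_\infty\not\equiv0$. If the distance from $X_L$ to all lines tends to infinity, then $(-\Delta+4)F_\infty=0$, which is impossible. If it stays bounded for exactly one line, then $F_\infty$ is a multiple of $H'$, and this multiple is zero by \eqref{value}. If it stays bounded for two lines, then $F_\infty=0$ because $T_v=0$. Each case is a contradiction.

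The last assertion follows by reversing the orientation of the lines.
\end{proof}

\subsection{Inverting the linearized operator}

We allow each outgoing end to rotate and to shift. For $p=(a,b)\in\RR^k\times\RR^k$ put
\[
Y_p:=\sum_i\chi_{e_i}\,(a_iJX+Lb_in_i),\qquad \mathcal T(p,\varphi):=\cL_0(\varphi-Y_p\cdot\nabla u_0).
\]
On the $i$-th outgoing end, $Y_p\cdot\nabla u_0=\pm(a_is+Lb_i)H'(t)$ up to exponentially decaying terms. The field $Y_p$ is an infinitesimal rigid motion there. Hence $\cL_0(Y_p\cdot\nabla u_0)$ belongs to $\cH^0$, with norm $O(e^{C_0\delta L}|p|)$.

\begin{lemma}\label{lem-inv}
For small $\delta$ and large $L$ the map $\mathcal T:\RR^{2k}\times\cH^2\to\cH^0$ is invertible, and $\|\mathcal T^{-1}\|=O(e^{C_0\delta L})$.
\end{lemma}

\begin{proof}
Let $f=\mathcal T(p,\varphi)$. Lemma~\ref{lem-int} applies to $F:=\varphi-Y_p\cdot\nabla u_0$ and gives $N\le CL\|f\|_0$. On the outgoing edge of $\ell_i$, the projection $\phi_\gamma$ has the asymptote $\mp\sigma(a_is+Lb_i)$. The computation leading to \eqref{phi2} shows that the two differ by $O(N+\|f\|_0)$ for $s\ge2RL$. Evaluating at $s=2RL$ and $s=3RL$, we get $|p|\le C\|f\|_0$. So $|\varphi|\le CL\|f\|_0$ in $B_{3RL}$, and Lemma~\ref{lem-ext} gives $\|\varphi\|_2\le Ce^{C_0\delta L}\|f\|_0$. Thus $\mathcal T$ is injective with closed range, and the asserted bound holds on the range.

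Suppose that $F^*\in e^{\delta\varpi}L^2$ annihilates the range. Then $\cL_0F^*=0$. For small $\delta$, Lemma~\ref{lem-asym} applies to $F^*$, with $\delta_0$ independent of $L$. We also have $\int F^*\cL_0(Y_p\cdot\nabla u_0)\,\dd X=0$ for all $p$. By Green's formula this says that both asymptotic coefficients of $F^*$ vanish on every outgoing end. The last assertion of Lemma~\ref{lem-int} now gives $F^*=0$.
\end{proof}

\subsection{The nonlinear problem}

For small $p$ the map
\[
\Phi_p(X):=X+\sum_i\chi_{e_i}(X)\,(R_{a_i}X-X+Lb_in_i)
\]
is a diffeomorphism of the plane. It is the identity in $B_{RL}$ and around the incoming ends, and it is a rigid motion around each outgoing end outside $B_{2RL}$.

\begin{proposition}\label{prop-glue}
Fix a sufficiently small $\delta$. For large $L$ there are $p=(a,b)$ and $\varphi$, depending continuously on $h$, such that
\[
|p|+\|\varphi\|_2=O(e^{-0.89L})
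\]
and $u:=(u_0+\varphi)\circ\Phi_p^{-1}$ solves \eqref{AC}. This solution is $2k$-ended, and its ends have the directions \eqref{dirs}.
\end{proposition}

\begin{proof}
Let $\Delta_p$ be the Laplacian of the Euclidean metric pulled back by $\Phi_p$. We have to solve
\[
\mathcal N(p,\varphi):=\Delta_p(u_0+\varphi)-W'(u_0+\varphi)=0 .
\]
The coefficients of $\Delta_p-\Delta$ depend smoothly on $p$, uniformly in $X$. Outside $B_{2RL}$ they are supported where $\nabla u_0=O(e^{-c|X|})$. Also $\cH^2\subset L^\infty$. Hence $\mathcal N$ is a smooth map from a fixed neighborhood of $0$ in $\RR^{2k}\times\cH^2$ to $\cH^0$, with second derivative $O(e^{C_0\delta L})$. Moreover,
\[
\mathcal N(0,0)=E,\qquad \mathcal N'(0,0)(p,\varphi)=-\mathcal T(p,\varphi)+Y_p\cdot\nabla E .
\]
By Lemma~\ref{lem-err} and the decay of $E$ outside $B_{RL}$, both $\|E\|_0$ and $\|Y_p\cdot\nabla E\|_0/|p|$ are $O(e^{-0.9L+C_0\delta L})$. For small $\delta$, Lemma~\ref{lem-inv} and the contraction principle give a unique small solution, and it obeys the stated bound. For fixed $L$ the maps $\mathcal N$ and $\mathcal T$ depend continuously on $h$, and so does the fixed point. The last assertion follows from \eqref{near1} and the exponential decay of $\varphi$.
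\end{proof}

\section{Tension of the edges and directions of the ends}\label{sec5}

Let $u$ be the solution of Proposition~\ref{prop-glue}, let $U$ be its potential from Section~\ref{sec2}, and put
\[
\rho:=e^{-\sqrt3L}.
\]
We only know that $u=u_0+O(e^{-0.89L})$ in $B_{RL}$, but we must find the angles $a_i$ up to $o(\rho)$. This is possible because the tension of an edge is quadratic in the deviation of $u$ from a one-dimensional profile, and $0.89>\sqrt3/2$.

\subsection{Tension vectors}

In each cell $C$ we choose a point $X_C$ to which no line is near, as follows. If $C$ borders $\ell_0$, we take $X_C$ at height $y=\pm L$. It lies above or below the midpoint of the edge $\overline C\cap\ell_0$ if that edge is principal, and above or below the point of this edge at distance $L/2$ from its endpoint otherwise.

All other cells lie in $\{|y|>L\}$. Each of them contains a disk of radius $0.47L$: this is clear for an unbounded cell, while in a bounded cell a largest inscribed disk touches three lines and Lemma~\ref{lem-geo}(i) applies. We take the center of such a disk. We may assume that $R$ was chosen so that all $X_C$ lie in $B_{RL}$.

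For an edge $\gamma\subset\ell_i$ let $C_\pm$ be the adjacent cells on which $\pm\bar t_i>0$. The \emph{tension vector} of $\gamma$ is
\[
T_\gamma:=\nabla U(X_{C_+})-\nabla U(X_{C_-}).
\]

\begin{lemma}\label{lem-tension}
For every edge $\gamma\subset\ell_i$ we have $T_\gamma=\sigma n_i+o(1)$. More precisely:
\begin{itemize}
\item[(a)] $T_\gamma=\sigma n_i+o(\rho)$ if $\gamma$ is incoming, and $T_\gamma=\sigma R_{a_i}n_i+o(\rho)$ if $\gamma$ is outgoing;
\item[(b)] $|T_\gamma|=\sigma+o(\rho)$ if $\gamma$ is bounded and not principal;
\item[(c)] if $\gamma$ is the principal edge between $\ell_l$ and $\ell_{l+1}$, then
\[
|T_\gamma|=\sigma+\tau_l+o(\rho),\qquad \tau_l:=K_l\,e^{-\sqrt3h_l}\rho,
\]
where $K_l>0$ does not depend on $L$, $h$ or $h_*$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In an unbounded cell, move from $X_C$ to infinity along a ray on which the distances to all lines increase linearly. On the image of this ray under $\Phi_p$, the quantity $|1-u^2|+|\nabla u|$ is $O(e^{-0.89L})$ and decays exponentially outside $B_{RL}$. So $\nabla U(X_C)$ differs from the limit of $\nabla U$ at infinity by $O(Le^{-1.78L})=o(\rho)$. The jumps of these limits were found in Section~\ref{sec2}.

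(b) By convexity, no line other than $\ell_i$ is near the segment $[X_{C_-},X_{C_+}]$, and $|y|\ge L$ on it. By Lemma~\ref{lem-err}, we have $\pm u=H(t)+O(e^{-0.89L})$ on the segment, with $t=t_i$ affine. We may take the upper sign. Then $u_t-g$ and $u_s$ are $O(e^{-0.89L})$. At the endpoints, $u-\frac13u^3=\pm\frac\sigma2+O(e^{-1.78L})$. Integrating \eqref{Ut} and \eqref{Us} gives
\[
T_\gamma\cdot n_i=\sigma+O(Le^{-1.78L}),\qquad T_\gamma\cdot e_i=O(Le^{-0.89L}).
\]
Hence $|T_\gamma|=\sigma+O(L^2e^{-1.78L})$.

(c) Now the segment is perpendicular to $\gamma$ and passes through its midpoint. Let $s_1$ and $s_2$ be the distances, measured along $\ell_0$, from the two endpoints of $\gamma$, so that $s_1+s_2=L+h_l$. By Lemma~\ref{lem-err} and \eqref{tail}, near the segment we have, after a change of sign if needed,
\[
u=H(t)+(A_1+A_2)\psi(t)+O(e^{-0.89L}),\qquad A_j:=\kappa_je^{-\sqrt3s_j}=O(\sqrt\rho).
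\]
Here $\kappa_1,\kappa_2<0$ are fixed numbers. By \eqref{psi}, up to $O(e^{-0.89L})$,
\[
u_t-g=(A_1+A_2)\sech t,\qquad u_s=\pm\sqrt3\,(A_1-A_2)\psi .
\]
Note that $L\sqrt\rho\,e^{-0.89L}=o(\rho)$. So \eqref{Ut} and \eqref{psi} give
\[
T_\gamma\cdot n_0=\sigma+(A_1+A_2)^2-(A_1-A_2)^2+o(\rho)=\sigma+4\kappa_1\kappa_2e^{-\sqrt3h_l}\rho+o(\rho).
\]
Since $\psi$ is orthogonal to $H'$, formula \eqref{Us} gives $T_\gamma\cdot e_0=O(Le^{-0.89L})$, which changes $|T_\gamma|$ by $o(\rho)$. This proves (c) with $K_l=4\kappa_1\kappa_2$.
\end{proof}

\subsection{Breaking of the lines}

\begin{lemma}\label{lem-break}
For $l=1,\dots,k-2$ we have $\sigma S_l(a)=\epsilon\,\tau_l+o(\rho)$.
\end{lemma}

\begin{proof}
Consider a vertex $v=\{i,j\}$. Let $T_i^\pm$ be the tension vectors of the two adjacent edges of $\ell_i$ on which $\pm\bar t_j>0$, and define $T_j^\pm$ likewise. They are differences of the values of $\nabla U$ at the same four points, so
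\[
T_i^+-T_i^-=T_j^+-T_j^-=:\Theta_v .
\]
Since $|T_i^+|^2-|T_i^-|^2=\Theta_v\cdot(T_i^++T_i^-)$, we have
\[
\Theta_v\cdot\big(n_i+o(1)\big)=|T_i^+|-|T_i^-|,\qquad
\Theta_v\cdot\big(n_j+o(1)\big)=|T_j^+|-|T_j^-| .
\]
The vectors $n_i$ and $n_j$ are fixed and independent. By Lemma~\ref{lem-tension}, therefore, $\Theta_v=o(\rho)$ unless $v$ is principal.

Let $v=\{0,l\}$ and put $\tau_0=\tau_{k-1}=0$. The half-plane $\bar t_l>0$ lies to the left of $\ell_l$. Hence $\Theta_v=O(\rho)$ and
\[
\Theta_v\cdot n_0=\epsilon(\tau_{l-1}-\tau_l)+o(\rho).
\]
Now add the increments of the tension vector along $\ell_l$, from the incoming to the outgoing edge. By Lemma~\ref{lem-tension}(a),
\[
\sigma(R_{a_l}n_l-n_l)=\Theta_{\{0,l\}}+o(\rho).
\]
So $a_l=O(\rho)$, and the left-hand side equals $-\sigma a_le_l+O(\rho^2)$. Taking the scalar product with $n_0$ yields
\[
\sigma a_l\cos\beta_l=\epsilon(\tau_l-\tau_{l-1})+o(\rho).
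\]
It remains to sum over $l$.
\end{proof}

\subsection{Finalizing the proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm-main}]
Given $\Lambda$, choose $h_*$ so that for all $l$ and for both signs $\epsilon$,
\[
K_le^{-\sqrt3h_*}<\frac{\sigma}{2\Lambda},\qquad K_le^{\sqrt3h_*}>2\sigma\Lambda .
\]
Let $a^\circ$ satisfy the assumptions of the theorem. Put $\epsilon:=\sgn S_1(a^\circ)$ and define $L$ by $\rho=|S_1(a^\circ)|$. If $a_*$ is small, then $L$ is large, and Proposition~\ref{prop-glue} gives a continuous map $h\mapsto a(h)$ on the cube $[-h_*,h_*]^{k-2}$.

By Lemma~\ref{lem-break}, the function $S_l(a(h))-S_l(a^\circ)$ has opposite signs on the two faces $h_l=\pm h_*$. By the Poincar\'e--Miranda theorem there is a point $h$ at which all these $k-2$ functions vanish. Then $a_l(h)=a_l^\circ$ for $1\le l\le k-2$. Both $a(h)$ and $a^\circ$ are small and give balanced directions, so $a(h)=a^\circ$.
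\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor-main}]
(i) Take $a_l=\tau/\cos\beta_l$ for $1\le l\le k-2$, with small $\tau>0$, so that $S_l(a)=l\tau$. The balancing condition gives $\sum_ia_in_i=O(\tau^2)$, that is,
\begin{align*}
a_{k-1}\cos\beta_{k-1}&=-(k-2)\tau+O(\tau^2),\\
a_0&=\tau\sum_{l=1}^{k-2}(\tan\beta_{k-1}-\tan\beta_l)+O(\tau^2).
\end{align*}
So all $a_i$ are small and non-zero, and no two of the directions \eqref{dirs} are opposite. Theorem~\ref{thm-main} applies with $\Lambda=k$.

(ii) A global rotation angle, $\beta$ and $(a_1,\dots,a_{k-2})$ are local coordinates on the balanced configurations. For every rotation angle and almost every $\beta\in\mathcal B$, the attained values of $(a_1,\dots,a_{k-2})$ contain a non-empty open set. The assertion follows from Fubini's theorem.

(iii) The solution $u$ of (i) has finite Morse index \cite{klp1}, and this bounds the index of its rescalings. By the asymptotics along the ends, the energy measures of $u(\cdot/\varepsilon)$ converge to $\sigma$ times the length measure on the $2k$ radii in the directions of the ends.
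\end{proof}

\end{document}
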